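\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathbb{C}_+}
\newcommand{\ee}{\mathbb{E}\,}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}\,}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{Av}

\begin{document}

\title[The Quantum Sun Model]{Localization and Poisson Statistics in the Quantum Sun Model up to the Avalanche Threshold}
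\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{47B80, 82B44}
\keywords{Many-body localization, quantum avalanche, eigenvalue statistics, hierarchical operators}

\begin{abstract}
We carry the Schur complement analysis of hierarchical random operators over to the quantum sun model, in which the $n$-th of $N$ spins in random fields is coupled with strength $\alpha^n$ to a finite bath. In the whole range $\alpha<1/\sqrt2$ predicted by avalanche theory, we prove many-body localization for every bath and every coupling constant. If the bath is non-degenerate, we also prove Poisson statistics at almost every energy. Previously, localization was known for $\alpha<1/8$ and Poisson statistics for sufficiently small $\alpha$. Our localization bound admits arbitrary diagonal interactions between the spins, and the threshold is optimal in the class of Hamiltonians to which it applies.
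\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Whether Anderson localization survives interactions at positive energy density is a central question about disordered quantum systems~\cite{BAA}. For strongly disordered spin chains, J.~Imbrie~\cite{Imb} gave an affirmative answer under a hypothesis on level spacings (see~\cite{Huv} for a recent survey). The main threat to many-body localization is thought to come from rare regions of weak disorder. Such a region acts as a small bath, and each spin it thermalizes makes it a better bath for the next one. W.~De Roeck and F.~Huveneers~\cite{DRHu} argued that this avalanche is governed by two competing exponentials. If the $n$-th spin is coupled with strength $\alpha^n$, its golden rule relaxation rate $\alpha^{2n}$ has to be compared with the level spacing $2^{-n}$. The avalanche should therefore stop whenever $\alpha<1/\sqrt2$.

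The quantum sun model~\cite{DRHu,LHD,SV} isolates this mechanism, and numerical studies find a transition close to the predicted value. The only rigorous results we know of are due to W.~De Roeck and A.~Hannani~\cite{DRHa}. They proved localization for $\alpha<1/8$ and Poisson statistics for $\alpha\le\alpha_0$ with some $\alpha_0<1/2$, and they recorded the conjecture that both hold for all $\alpha<1/\sqrt2$. The purpose of this paper is to prove that conjecture, in the form given in Section~\ref{mainresults}. For $\alpha>1/2$ the coupling is exponentially larger than the level spacing, so perturbation theory in operator norm is not available.

Our method comes from one-particle theory. P.~von Soosten and S.~Warzel~\cite{vSW} analyzed the hierarchical Anderson model one level at a time by Schur complements. They used the Herglotz property of the result to average over the disorder, and they derived Poisson statistics by deleting the top levels of the hierarchy. The configuration space of the quantum sun carries the same hierarchy, an analogy which was explored in~\cite{SHDV} for the related ultrametric ensemble~\cite{FOR,vSW2}. The difference is that the quantum sun has one random field per level, where the hierarchical Anderson model has one random variable per site. We show that this is enough.

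We turn to the definition of the model. Fix the dimension $d\ge1$ of the bath and let
\[\Sigma_N=\{1,\dots,d\}\times\{\pm1\}^N,\qquad D_N=|\Sigma_N|=d\,2^N .\]
Configurations are written $x=(a,\sigma_1,\dots,\sigma_N)$. On $\ell^2(\Sigma_N)$, the Pauli operator $Z_n$ multiplies by $\sigma_n$ and $X_n$ reverses $\sigma_n$. Operators on $\ell^2(\Sigma_n)$ with $n\le N$ are extended by tensoring with the identity. We consider
\begin{equation}\label{eq:H}
H_N=K+\sum_{n=1}^N h_nZ_n ,
\end{equation}
where $K$ is a deterministic self-adjoint operator and the $h_n$ are independent with a common density $\varrho\in L^\infty$. Random $K$ independent of the fields are covered by conditioning.

The hierarchical distance $\dist(x,y)$ is the largest index at which the spins of $x$ and $y$ differ, and it is zero if they all agree. We decompose
\[K=W_0+W_1+\dots+W_N,\]
where $W_n$ retains the matrix elements $K(x,y)$ with $\dist(x,y)=n$. For an operator in dimension $D$ we write $\|A\|_2^2=D^{-1}\tr A^*A$.

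\begin{assumption}\label{ass}
There are $g>0$ and $\alpha\in(0,1)$ such that $\|W_n\|_2\le g\alpha^n$ for $1\le n\le N$.
\end{assumption}

The constant $g$ need not be small, and nothing is required of $W_0$. The following examples are included.
\begin{enumerate}
\item The quantum sun model is
\begin{equation}\label{eq:sun}
H_N=H_0+\sum_{n=1}^N\left(h_nZ_n+g\alpha^nB_nX_n\right),
\end{equation}
with self-adjoint operators $H_0$ and $B_n$ on the bath and $\|B_n\|\le1$.
\item More generally, we say that the sequence $(H_N)$ is of \emph{sun type} if $W_0=H_0$ acts on the bath and each $W_n$ with $n\ge1$ acts on $\ell^2(\Sigma_n)$, none of these operators depends on $N$, and $\|W_n\|\le g\alpha^n$ for $n\ge1$.
\item Assumption~\ref{ass} holds whenever $\|[K,Z_n]\|\le2g\alpha^n$ for all $n$. In particular, one may add any function of $Z_1,\dots,Z_N$ to~\eqref{eq:sun}, such as the interactions between the conserved spins of a localized chain.
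\end{enumerate}

\section{Main Results}\label{mainresults}

We write $\mathbb{E}$ for the expectation over the fields and $\av_x$ for the uniform average over configurations. The joint average is $\mathbf{E}=\ee\av_x$, with associated probability $\PP$. The small parameter at level $n$ is
\[\varepsilon_n=\|\varrho\|_\infty\,g\,\sqrt d\;\theta^n,\qquad \theta=\sqrt2\,\alpha .\]
Our first result labels the eigenvectors by spin configurations.

\begin{theorem}[Localization]\label{thm:loc}
Suppose Assumption~\ref{ass} holds with $\alpha<1/\sqrt2$. Then any measurably chosen orthonormal eigenbasis of $H_N$ can be indexed as $(\psi_x)_{x\in\Sigma_N}$ in such a way that
\begin{equation}\label{eq:loc}
\EE\|(Z_m-\sigma_m)\psi_x\|^2\le\frac{100}{(1-\sqrt\theta)^2}\,\varepsilon_m
\end{equation}
for all $1\le m\le N$. If $(H_N)$ is of sun type and $\alpha<2^{-3/2}$, then in addition
\begin{equation}\label{eq:locall}
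\ee\sup_{N\ge m}\,\max_{x\in\Sigma_N}\|(Z_m-\sigma_m)\psi_x\|^2\le C\,(2\theta)^m
\end{equation}
with $C<\infty$ independent of $m$.
\end{theorem}

The proof is given in Section~\ref{localization}. The bound~\eqref{eq:loc} is uniform in $N$ and $W_0$. It becomes small once $m$ exceeds $\ln(\|\varrho\|_\infty g\sqrt d)/\ln(1/\theta)$ by a constant depending only on $\alpha$, and this is the length at which an avalanche is predicted to stop~\cite{DRHu}. If the bath sits in the middle of a chain and the couplings decay like $e^{-r/\zeta}$ in the distance $r$, we may enumerate the two sides alternately. The condition on $\alpha$ then reads $\zeta<1/\ln2$.

The operators $\tau_m=\sum_x\sigma_m|\psi_x\rangle\langle\psi_x|$ commute with $H_N$ and with each other, and the left side of~\eqref{eq:loc} equals $\ee\|Z_m-\tau_m\|_2^2$. Thus every distant spin is close to an exact integral of motion. This has the usual consequences for the dynamics and for the inverse participation ratios (IPRs) $\|\psi\|_4^4=\sum_y|\psi(y)|^4$.

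\begin{corollary}[Dynamics and IPRs]\label{cor:ipr}
If Assumption~\ref{ass} holds with $\alpha<1/\sqrt2$, there is $C<\infty$ depending only on $\alpha$ such that for $1\le m\le N$
\[\ee\sup_{t\in\rr}\|e^{itH_N}Z_me^{-itH_N}-Z_m\|_2^2\le C\varepsilon_m,\qquad
\PP\Big(\|\psi_x\|_4^4<\frac1{4D_m}\Big)\le C\varepsilon_m .\]
\end{corollary}

The value $1/\sqrt2$ cannot be improved under Assumption~\ref{ass}. To see this, let $\Phi_n$ be independent GOE matrices on $\ell^2(\Sigma_n)$ whose off-diagonal entries have variance $D_n^{-1}$, and let
\begin{equation}\label{eq:goe}
K=\sum_{n=1}^N\alpha^n\Phi_n .
\end{equation}
Assumption~\ref{ass} holds with the integrable constant $g=(1-\alpha)^{-1}\sup_n\|\Phi_n\|_2$, so typical IPRs remain of order one if $\alpha<1/\sqrt2$.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $K$ be given by~\eqref{eq:goe} with $1/\sqrt2<\alpha<1$, and let $\ee|h_1|<\infty$. Then the normalized eigenvectors $\psi_i$ of $H_N$ satisfy
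\[\ee\frac1{D_N}\sum_i\|\psi_i\|_4^4\le CN^2\theta^{-N}.\]
\end{proposition}

The model~\eqref{eq:goe} therefore has a localization transition exactly at $\alpha=1/\sqrt2$. The short proof is in Appendix~\ref{app:sharp}.

Our second main result concerns the eigenvalues. Assuming $v=\ee h_1^2<\infty$, we rescale them near an energy $E\in\rr$ by the mean spacing:
\[\mu_N=\sum_{\lambda\in\spec H_N}\delta_{(\lambda-E)/\Delta_N},\qquad \Delta_N=\frac{\sqrt{2\pi vN}}{D_N}.\]

\begin{theorem}[Poisson statistics]\label{thm:poisson}
Let $(H_N)$ be of sun type with $\alpha<1/\sqrt2$. Suppose that $H_0$ has simple spectrum and that $\varrho$ has bounded variation and finite second moment. Then, for Lebesgue almost every $E$, the process $\mu_N$ converges in distribution to the Poisson process of intensity one. If $\alpha<1/2$, this holds for every $E$ with
\begin{equation}\label{eq:anti}
2E\notin\spec H_0+\spec H_0 .
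\end{equation}
\end{theorem}

Uniformly distributed fields are allowed. Simplicity cannot be dropped, since a bath qubit which is coupled to nothing would double every level. If $H_0$ is a GOE matrix, as in~\cite{SV}, its trace is an independent continuous shift of the energy. By Fubini's theorem the conclusion then holds at every fixed $E$, for all $\alpha<1/\sqrt2$.

We close this section with a comparison to~\cite{DRHa}. The localization theorem there concerns all eigenvectors at once, and~\eqref{eq:locall} extends a statement of that kind from $\alpha<1/8$ to $\alpha<2^{-3/2}$. In the remaining range we control all but an arbitrarily small fraction of the eigenvectors. Poisson statistics are proved in~\cite{DRHa} at $E=0$, for simple $H_0$ satisfying~\eqref{eq:anti}, so that result is contained in the last sentence of Theorem~\ref{thm:poisson}. We follow~\cite{DRHa} in tracking the spectrum as spins are added and in reducing Poisson statistics to the absence of near-degeneracies. The main new ingredients are an exact averaged golden rule (Lemma~\ref{lem:golden}), the approximation of $Z_m$ by a function of the Hamiltonian, and a level separation bound which is independent of the dimension (Lemma~\ref{lem:log}). We do not prove delocalization for~\eqref{eq:sun} itself when $\alpha>1/\sqrt2$, and that side of the predicted transition remains open.

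\section{The Renormalization Step}\label{step}

For $0\le n\le N$ and $s\in\{\pm1\}^{N-n}$, the configurations with $(\sigma_{n+1},\dots,\sigma_N)=s$ form a ball $\Lambda_s$ of radius $n$. Let $H_{n,s}$ be the restriction of $K+\sum_{j\le n}h_jZ_j$ to $\ell^2(\Lambda_s)$. It depends only on the fields $h_1,\dots,h_n$, and it equals $H_N$ when $n=N$. Splitting the ball according to $\sigma_n$ gives
\begin{equation}\label{eq:block}
H_{n,s}=\begin{pmatrix}H_{n-1,(+,s)}+h_n&V_{n,s}\\V_{n,s}^*&H_{n-1,(-,s)}-h_n\end{pmatrix}.
\end{equation}
The off-diagonal part is the restriction of $W_n$, and we call the diagonal part $H^0_{n,s}$. The following identity measures how far the coupling spreads an eigenvector of $H^0_{n,s}$ in energy. It is obtained by moving the random parameter into the complex plane, as in the Lloyd model~\cite{Llo} and in~\cite[App.~A]{vSW}.

\begin{lemma}\label{lem:golden}
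Let $A$ and $A'$ be self-adjoint matrices and set
\[H(\omega)=\begin{pmatrix}A&V\\V^*&A'+\omega\end{pmatrix}.\]
Suppose $A\varphi=e\varphi$ with $\|\varphi\|=1$, and let $\nu_\omega$ be the spectral measure of $H(\omega)$ for $\varphi\oplus0$. Then, for every $\eta>0$,
\[\int_\rr\int\frac{(\lambda-e)^2}{(\lambda-e)^2+\eta^2}\,\nu_\omega(d\lambda)\,d\omega=\frac\pi\eta\,\|V^*\varphi\|^2 .\]
\end{lemma}

\begin{proof}
Let $z=e+i\eta$. If $\im\omega\le0$, then $\im(H(\omega)-z)\le-\eta$, so the inverse exists and has norm at most $\eta^{-1}$. By the Schur complement formula, its expectation in $\varphi\oplus0$ is
\[G(\omega)=\big\langle\varphi,\big(A-z-V(A'+\omega-z)^{-1}V^*\big)^{-1}\varphi\big\rangle=\frac i\eta-\frac{\|V^*\varphi\|^2}{\eta^2\omega}+\OO(|\omega|^{-2}).\]
The function $u=1-\eta\im G$ is bounded, non-negative and harmonic in the closed lower half-plane. For real $\omega$ it equals the inner integral in the statement. The Poisson formula and monotone convergence give
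\[\int_\rr u(\omega)\,d\omega=\lim_{y\to\infty}\int_\rr\frac{y^2\,u(\omega)}{\omega^2+y^2}\,d\omega=\lim_{y\to\infty}\pi y\,u(-iy)=\frac\pi\eta\|V^*\varphi\|^2 .\qedhere\]
\end{proof}

At level $n$ we resolve energies on the scale
\[\eta_n=g\alpha^nD_n^{-1/2}=g\,d^{-1/2}(\theta/2)^n,\]
which is the geometric mean of the golden rule width $g^2\alpha^{2n}$ and $D_n^{-1}$. Put $c_n(t)=\min\{1,t^2/\eta_n^2\}$. Let $(\varphi_i)$ and $(\chi_j)$ be orthonormal eigenbases of $H^0_{n,s}$ and $H_{n,s}$, with eigenvalues $e_i$ and $e_j'$, and define
\begin{equation}\label{eq:Gamma}
\Gamma_n=\frac1{D_N}\sum_s\sum_{i,j}|\langle\varphi_i,\chi_j\rangle|^2\,c_n(e_j'-e_i).
\end{equation}
This quantity does not depend on the choice of the bases.

\begin{corollary}\label{cor:Gamma}
Under Assumption~\ref{ass}, $\ee\Gamma_n\le\pi\varepsilon_n$.
\end{corollary}

\begin{proof}
Condition on $h_1,\dots,h_{n-1}$ and choose each $\varphi_i$ in one of the two blocks of~\eqref{eq:block}, independently of $h_n$. After subtracting $\pm h_n$ from the matrix, Lemma~\ref{lem:golden} applies with $\omega=\mp2h_n$. This variable has density at most $\|\varrho\|_\infty/2$, and $c_n(t)\le2t^2/(t^2+\eta_n^2)$. Hence
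\[\ee\Gamma_n\le\pi\|\varrho\|_\infty\|W_n\|_2^2/\eta_n\le\pi\varepsilon_n .\qedhere\]
\end{proof}

Next we attach labels to the eigenvalues. We construct functions $\lambda_n$ on $\Sigma_N$ whose restriction to each ball $\Lambda_s$ of radius $n$ enumerates the spectrum of $H_{n,s}$ with multiplicity. For $n=0$ we use the increasing order. Given $\lambda_{n-1}$, the function
\[\lambda_n^0(x)=\lambda_{n-1}(x)+\sigma_nh_n\]
enumerates the spectra of the $H^0_{n,s}$. On each ball we let $\lambda_n$ be the enumeration which minimizes $\sum_xc_n(\lambda_n(x)-\lambda^0_n(x))$, with ties broken by a fixed rule. We call $x$ \emph{$n$-resonant} if $|\lambda^0_n(x)-\lambda^0_n(y)|<\eta_n$ for some $y$ with $\dist(x,y)=n$. The fraction of $n$-resonant configurations is denoted by $R_n$.

\begin{proposition}\label{prop:labels}
We have $\av_xc_n(\lambda_n(x)-\lambda^0_n(x))\le\Gamma_n$ and $\ee R_n\le\varepsilon_n/2$. In particular,
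\begin{equation}\label{eq:move}
\PP\big(|\lambda_n(x)-\lambda_{n-1}(x)-\sigma_nh_n|\ge\eta_n\big)\le\pi\varepsilon_n .
\end{equation}
\end{proposition}

\begin{proof}
The first bound is the argument of Hoffman and Wielandt~\cite{HW}. The matrix $|\langle\varphi_i,\chi_j\rangle|^2$ in~\eqref{eq:Gamma} is doubly stochastic, hence a convex combination of permutation matrices, and one of these does at least as well as the combination.

For the second bound, each of the $D_n/2$ configurations $y$ at distance $n$ from $x$ produces a resonance only if $h_n$ lies in an interval of length $\eta_n$ determined by the earlier fields. Thus $\ee R_n\le\|\varrho\|_\infty\eta_nD_n/2=\varepsilon_n/2$.
\end{proof}

\section{Proof of Localization}\label{localization}

The two blocks in~\eqref{eq:block} have nearly disjoint spectra at resolution $\eta_n$, and the coupling hardly moves spectral weight on this scale. The value of a spin can therefore be read off from the energy. We now construct the function which does so.

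\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Fix $m$. For $m-1\le n\le N$ we define random functions $f_{n,s}:\rr\to[-1,1]$ with Lipschitz constant at most $2/\eta_n$, and we set
\[F_n=\bigoplus_sf_{n,s}(H_{n,s}),\qquad \phi_n(x)=f_{n,s}(\lambda_n(x))\quad\text{for }x\in\Lambda_s .\]
The spin $\sigma_m$ is constant on each ball of radius $m-1$, and we let $f_{m-1,s}$ be this constant. Thus $F_{m-1}=Z_m$ and $\phi_{m-1}(x)=\sigma_m$.

To pass from $n-1$ to $n$, we prescribe
\begin{equation}\label{eq:prescribe}
f_{n,s}(\lambda^0_n(x))=\phi_{n-1}(x)\quad\text{for all $x\in\Lambda_s$ which are not $n$-resonant.}
\end{equation}
Any two such configurations satisfy
\[|\phi_{n-1}(x)-\phi_{n-1}(y)|\le\frac2{\eta_n}\,|\lambda^0_n(x)-\lambda^0_n(y)| .\]
If their $n$-th spins agree, this follows from the induction hypothesis and $\eta_n\le\eta_{n-1}$. Otherwise the right side is at least $2$. So~\eqref{eq:prescribe} is consistent, and linear interpolation, continued by constants, gives the required function. If all of $\Lambda_s$ is resonant we take $f_{n,s}=0$.

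Now $|f_{n,s}(t)-f_{n,s}(t')|^2\le4c_n(t-t')$, and in the notation of~\eqref{eq:Gamma}
\[\big\langle\varphi_i,\big(f_{n,s}(H_{n,s})-f_{n,s}(H^0_{n,s})\big)\chi_j\big\rangle=\big(f_{n,s}(e_j')-f_{n,s}(e_i)\big)\langle\varphi_i,\chi_j\rangle .\]
Hence $F_n^0=\bigoplus_sf_{n,s}(H^0_{n,s})$ satisfies $\|F_n-F^0_n\|_2^2\le4\Gamma_n$. The operators $F_n^0$ and $F_{n-1}$ are both diagonal in an eigenbasis of the blocks of level $n-1$. By~\eqref{eq:prescribe} their entries differ only at resonant labels, so $\|F^0_n-F_{n-1}\|_2^2\le4R_n$. The same two bounds hold for the functions $\phi_n$ by Proposition~\ref{prop:labels}. Therefore
\begin{equation}\label{eq:increment}
\max\Big\{\|F_n-F_{n-1}\|_2,\ \big(\av_x|\phi_n-\phi_{n-1}|^2\big)^{1/2}\Big\}\le\xi_n:=2\sqrt{\Gamma_n}+2\sqrt{R_n},
\end{equation}
and $(\ee\xi_n^2)^{1/2}\le(2\sqrt\pi+\sqrt2)\sqrt{\varepsilon_n}\le5\sqrt{\varepsilon_n}$. Summing over the levels yields
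\begin{equation}\label{eq:cauchy}
\max\big\{\ee\|F_l-F_k\|_2^2,\ \EE|\phi_l-\phi_k|^2\big\}\le\frac{25\,\varepsilon_{k+1}}{(1-\sqrt\theta)^2}
\end{equation}
for $m-1\le k\le l\le N$.

Index the given eigenbasis so that $H_N\psi_x=\lambda_N(x)\psi_x$. This indexing does not depend on $m$. Since $F_N\psi_x=\phi_N(x)\psi_x$, we have
\begin{equation}\label{eq:split}
(Z_m-\sigma_m)\psi_x=(F_{m-1}-F_N)\psi_x+(\phi_N(x)-\phi_{m-1}(x))\psi_x ,
\end{equation}
and~\eqref{eq:loc} follows from~\eqref{eq:cauchy}.

For a model of sun type, $H_{n,s}=H_n$ depends neither on $s$ nor on $N$. Consequently, for $n\ge m$, the operator $F_n$ acts on $\ell^2(\Sigma_n)$, the functions $\lambda_n$ and $\phi_n$ are functions on $\Sigma_n$, and all three depend only on $h_1,\dots,h_n$. Then~\eqref{eq:increment} bounds both $\|F_n-F_{n-1}\|$ and $\max_x|\phi_n-\phi_{n-1}|$ by $\sqrt{D_n}\,\xi_n$. The norm of~\eqref{eq:split} is thus at most $2\sum_{n\ge m}\sqrt{D_n}\,\xi_n$ for all $x$ and $N$. As $\ee D_n\xi_n^2\le C(2\theta)^n$, this proves~\eqref{eq:locall} when $2\theta<1$.
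\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ipr}]
Since $\tau_m$ commutes with $H_N$, the norm in the first assertion is at most $2\|Z_m-\tau_m\|_2$ for every $t$. Next, let $\Pi_k$ be the projection onto the ball of radius $k$ around $x$. Then
\begin{equation}\label{eq:ball}
\EE\|(1-\Pi_k)\psi_x\|^2\le\frac14\sum_{k<j\le N}\EE\|(Z_j-\sigma_j)\psi_x\|^2\le C\varepsilon_k .
\end{equation}
If $\|\Pi_m\psi_x\|^2\ge1/2$, the Cauchy--Schwarz inequality gives $\|\psi_x\|_4^4\ge(4D_m)^{-1}$. Markov's inequality completes the proof.
\end{proof}

\section{Proof of Poisson Statistics}\label{poisson}

Throughout this section the hypotheses of Theorem~\ref{thm:poisson} are in force. Since the labels no longer depend on the volume, we may take $x$ to be a uniformly distributed infinite configuration and use one probability $\PP$ for all $N$.

Each $H_N$ almost surely has simple spectrum. Indeed, its discriminant is a polynomial in the fields. This polynomial is non-zero by induction, because the eigenvalues of $H_N$ approach those of $H_{N-1}\pm h_N$ as $h_N\to\infty$. We need the following quantitative version, which takes the place of the Minami estimate~\cite{Min}.

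\begin{theorem}[Separation of levels]\label{thm:sep}
For every $\kappa\in(0,1/2)$, the expected fraction of eigenvalues of $H_N$ which lie within $\kappa^N$ of another eigenvalue tends to zero.
\end{theorem}

Following the treatment of Gaussian disorder in~\cite[App.~A]{vSW}, we will shift many random variables at once. Here the shift is in the direction of the spin configuration, so that it penalizes every flipped spin. The effect of such a perturbation is described by the next lemma, which is proved in Appendix~\ref{app:log}.

\begin{lemma}\label{lem:log}
Consider self-adjoint matrices
\[A=\begin{pmatrix}A_0&V\\V^*&A_1\end{pmatrix},\qquad\NN=\begin{pmatrix}0&0\\0&\NN_1\end{pmatrix},\]
where $A$ and $A_0$ have simple spectrum, $\NN_1\ge1$ and $\|V\|\le w$. For $\delta\in(0,1)$, let $S_\delta$ be the set of $t\in[0,1]$ for which $A+t\NN$ has two orthonormal eigenvectors, both with $\langle\psi,\NN\psi\rangle\le1/8$, whose eigenvalues differ by at most $\delta$. Then
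\[|S_\delta|\le\frac{C(A_0,w)}{\ln(1/\delta)},\]
where the constant depends only on $w$ and on the size, norm and smallest gap of $A_0$.
\end{lemma}

For $\delta=2^{-N}$ this bound is of order $1/N$, which is also the largest typical shift that $N$ uniformly distributed fields can accommodate. We gain the missing factor by passing to a measure under which a shift of size $M/N$ is possible, with $M$ large.

\begin{lemma}\label{lem:nondeg}
Let $x\mapsto x'$ act by a fixed-point-free permutation of $\Sigma_{n_0}$ and leave the other spins unchanged. Then $\lambda_N(x)-\lambda_N(x')$ converges $\PP$-almost surely to a non-zero limit.
\end{lemma}

\begin{proof}
Convergence follows from~\eqref{eq:move} and the Borel--Cantelli lemma, applied to $x$ and to $x'$. Let $\mathcal D$ be the event that the limit is zero. Almost surely on $\mathcal D$,
\begin{equation}\label{eq:close}
|\lambda_N(x)-\lambda_N(x')|\le2\sum_{j>N}\eta_j\le2^{-N}\quad\text{for all large }N.
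\end{equation}

\emph{Step 1: Change of measure.} Fix $n\ge n_0$ and $M>0$, and let $T=M/N$ with $N$ large. Take a version of $\varrho$ with finite total variation $\operatorname{TV}(\varrho)$ and set
\[\varrho_T(u)=\inf_{|t|\le T}\varrho(u+t),\qquad z_T=\int\varrho_T\ge1-2T\operatorname{TV}(\varrho).\]
Define $\QQ_N$ like $\PP$, except that
\[h_j=u_j-\sigma_jt/2\quad\text{for }n<j\le N .\]
Here $t$ is uniform on $[0,T]$, the $u_j$ have density $\varrho_T/z_T$, and these variables are independent of each other, of $x$ and of the remaining fields. The measure $\QQ_N$ is invariant under $x\mapsto x'$. We write $\QQ_N[Y]$ for expectations.

Given $t$ and $x$, the fields are independent and each modified field has density at most $\varrho/z_T$. Hence, for functions $Y\ge0$ of $(h,x)$ and large $N$,
\begin{equation}\label{eq:dom}
\QQ_N[Y]\le z_T^{-N}\,\EE Y\le C_M\,\EE Y .
\end{equation}
Let $\mathcal T_k$ be the $\sigma$-algebra generated by $(h_j,\sigma_j)_{j>k}$. If $\mathbf{E}(Y|\mathcal T_k)\le c$, then using the density bound only for $j\le k$ gives $\QQ_N[Y]\le z_T^{-k}c$. Since $z_T\to1$, we conclude that for fixed $k$ and non-negative $Y_N',Y_N''$,
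\begin{equation}\label{eq:transfer}
\mathbf{E}(Y_N'|\mathcal T_k)\le c\quad\Longrightarrow\quad\limsup_{N\to\infty}\QQ_N[Y_N'+Y_N'']\le c+C_M\sup_N\EE Y_N'' .
\end{equation}
We may approximate $\mathcal D^c$ in probability by events which depend on finitely many coordinates. Thus~\eqref{eq:transfer} implies
\begin{equation}\label{eq:Dlower}
\liminf_{N\to\infty}\QQ_N(\mathcal D)\ge\PP(\mathcal D).
\end{equation}

\emph{Step 2: Localization under $\QQ_N$.} Let $\psi_x$ be the eigenvectors of $H_N$ and fix $m\le k$. With the notation of Section~\ref{localization},
\[(Z_m-\sigma_m)\psi_x=(Z_m-F_k)\Pi_k\psi_x+(\phi_k(x)-\sigma_m)\psi_x+r_x ,\]
where
\[r_x=(Z_m-F_k)(1-\Pi_k)\psi_x+(F_k-F_N)\psi_x+(\phi_N(x)-\phi_k(x))\psi_x .\]
By~\eqref{eq:cauchy} and~\eqref{eq:ball}, $\EE\|r_x\|^2\le C\theta^k$ uniformly in $N\ge k$. The variable $\phi_k(x)-\sigma_m$ is independent of $\mathcal T_k$ and has mean square at most $C\theta^m$. For each ball $\Lambda_s$ of radius $k$, orthonormality of the $\psi_x$ gives
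\[\frac1{D_k}\sum_{x\in\Lambda_s}\|(Z_m-F_k)\Pi_k\psi_x\|^2\le\frac1{D_k}\tr\Pi_k(Z_m-F_k)^2=\|Z_m-F_k\|_2^2 .\]
The right side is also independent of $\mathcal T_k$, with mean at most $C\theta^m$. Applying~\eqref{eq:transfer} and then letting $k\to\infty$, we find
\[\limsup_{N\to\infty}\QQ_N\big[\|(Z_m-\sigma_m)\psi_x\|^2\big]\le C\theta^m\]
with $C$ independent of $M$ and $n$.

Now let $\NN=\frac12\sum_{n<j\le N}(1-\sigma_jZ_j)$, which counts the flipped spins beyond $n$. Then $\langle\psi,\NN\psi\rangle=\frac14\sum_{n<m\le N}\|(Z_m-\sigma_m)\psi\|^2$. By~\eqref{eq:dom} and~\eqref{eq:loc} we may sum the last estimate over $m$, which gives
\begin{equation}\label{eq:flips}
\limsup_{N\to\infty}\QQ_N\big(\langle\psi_x,\NN\psi_x\rangle>1/8\big)\le C\theta^n .
\end{equation}
The same bound holds for $\psi_{x'}$, with the same operator $\NN$.

\emph{Step 3: Averaging over the shift.} Under $\QQ_N$ we have
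\[H_N-\sum_{n<j\le N}\sigma_jh_j=A+t\NN,\qquad A=H_n+\sum_{n<j\le N}\big(u_j(Z_j-\sigma_j)+W_j\big),\]
and $t$ is independent of $(A,\NN)$. Because $W_j$ flips the $j$-th spin, the compression of $A$ to $\ker\NN$ is $A_0=H_n$. The off-diagonal block has norm at most $w=g/(1-\alpha)$. Both $A$ and $A_0$ almost surely have simple spectrum, since $(h_1,\dots,h_n,u)$ has a density.

If the inequality in~\eqref{eq:close} holds and neither $x$ nor $x'$ belongs to the event in~\eqref{eq:flips}, then $t\in S_\delta$ with $\delta=2^{-N}$. By Lemma~\ref{lem:log}, the conditional probability of $t\in S_\delta$ is at most $C(H_n,w)/(TN\ln2)$. The $\QQ_N$-probability that $\mathcal D$ occurs while the inequality in~\eqref{eq:close} fails tends to zero by~\eqref{eq:dom}. Together with~\eqref{eq:Dlower} and~\eqref{eq:flips}, this yields
\[\PP(\mathcal D)\le C\theta^n+\ee\min\Big\{1,\frac{C(H_n,w)}{M\ln2}\Big\}.\]
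Let first $M\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The statement does not refer to the labels, and the hypotheses remain true when $\alpha$ is increased towards $1/\sqrt2$. We may thus assume $\kappa<\theta/2$, so that $\kappa^N\le\eta_N/2$ for large $N$.

Let $y=y(x)$ be the label of the eigenvalue nearest to $\lambda_N(x)$ among the others. The map $x\mapsto y$ is at most two-to-one. Suppose that $|\lambda_N(x)-\lambda_N(y)|\le\kappa^N$. For each $m$, the Lipschitz bound of Section~\ref{localization} then gives $|\phi_N(x)-\phi_N(y)|\le1$. If the $m$-th spins of $x$ and $y$ differ, it follows that $|\phi_N-\sigma_m|\ge1/2$ at $x$ or at $y$. By~\eqref{eq:cauchy} this has probability at most $C\theta^m$. Summing over $m>n$, we obtain
\[\PP\big(|\lambda_N(x)-\lambda_N(y)|\le\kappa^N\big)\le C\theta^n+\sum\PP\big(|\lambda_N(x)-\lambda_N(x')|\le\kappa^N\big).\]
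The sum runs over the $D_n-1$ non-trivial powers $x\mapsto x'$ of a fixed cyclic permutation of $\Sigma_n$. Each term tends to zero as $N\to\infty$ by Lemma~\ref{lem:nondeg}, and $n$ is arbitrary.
\end{proof}

After the top levels of the hierarchy have been deleted, the spectrum consists of translates of $\spec H_m$ by signed sums of the remaining fields. These sums are not independent, but they hit small sets as if they were. The next proposition is a variant of the local random energy property~\cite{BCMN,BK} and is proved in Appendix~\ref{app:rem}. We write $\gamma_v$ for the centered Gaussian density of variance $v$.

\begin{proposition}\label{prop:rem}
Suppose that along a sequence $k\to\infty$ the deterministic Borel sets $S\subset\rr$ satisfy
\[S\cap(-S)=\emptyset,\qquad|S|=\OO(\sqrt k\,2^{-k}),\qquad2^k\int_S\gamma_{vk}\to\ell .\]
Then the number of $\sigma\in\{\pm1\}^k$ with $\sum_{j=1}^k\sigma_jh_j\in S$ converges in distribution to a Poisson variable of mean $\ell$.
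\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
We may assume~\eqref{eq:anti}, which excludes only finitely many energies. Choose $\beta\in(0,1)$ with $(\theta/2)^\beta<1/2$. If $\alpha<1/2$, we also require $\alpha^\beta<1/2$. Then choose $\kappa<1/2$ with $\kappa^\beta>1/2$. With $m=\lfloor\beta N\rfloor$ and $k=N-m$ we have
\[\eta_m=o(\Delta_N),\qquad\Delta_N=o(\kappa^m).\]
Let $\tilde\mu_N$ be defined like $\mu_N$ for the truncated operator $\tilde H_N=H_m+\sum_{m<j\le N}h_jZ_j$.

\emph{Step 1: The truncated process.} Let $e_i$ be the eigenvalues of $H_m-E$. Call $i$ isolated if $|e_i-e_j|>\kappa^m$ for all $j\ne i$ and $|e_i+e_j|>\kappa^m$ for all $j$. With $U=X_1\cdots X_m$, the numbers $\pm e_i$ are the eigenvalues of
\[(H_m-E)\oplus U(E-H_m)U .\]
These operators are again of sun type, with the same fields and with the bath Hamiltonian $(H_0-E)\oplus(E-H_0)$. The latter has simple spectrum by~\eqref{eq:anti}. Theorem~\ref{thm:sep} therefore shows that the expected number of non-isolated indices is $o(D_m)$.

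Let $J$ be a bounded Borel set. Under $\PP$, the sum $\sum_{m<j\le N}\sigma_jh_j$ has density $\OO(k^{-1/2})$ by the local limit theorem quoted in Appendix~\ref{app:rem}. The expected contribution of non-isolated indices to $\tilde\mu_N(J)$ is thus $o(D_m)\,2^k\Delta_Nk^{-1/2}=o(1)$. For large $N$, the contribution of the isolated indices is the number of signed sums in
\[S=\bigcup_{i\text{ isolated}}(\Delta_NJ-e_i),\]
because this union is disjoint. Moreover $S\cap(-S)=\emptyset$ and $|S|\le D_m\Delta_N|J|=\OO(\sqrt k\,2^{-k})$.

The operator $H_m-E-\sum_{j\le m}h_jZ_j$ is bounded uniformly in $m$. By Weyl's inequality, the $e_i$ can be matched with the values of $\sum_{j\le m}\sigma_jh_j$ on $\Sigma_m$ up to bounded errors. Since $\gamma_{vk}=\OO(N^{-1/2})$ and $\gamma_{vk}'=\OO(N^{-1})$, it follows that
\[2^k\int_S\gamma_{vk}=|J|\sqrt{2\pi vN}\,\av_x\gamma_{vk}\Big(\sum_{j\le m}\sigma_jh_j\Big)+o(1)\]
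in probability. Almost surely $m^{-1}\sum_{j\le m}h_j^2\to v$ and $m^{-1}\max_{j\le m}h_j^2\to0$. Lindeberg's theorem, applied to the signs, then shows that the first term converges to
\[|J|\sqrt{2\pi v}\,(\gamma_{(1-\beta)v}*\gamma_{\beta v})(0)=|J| .\]
The set $S$ is independent of $h_{m+1},\dots,h_N$. Applying Proposition~\ref{prop:rem} conditionally, along almost surely convergent subsequences, we find that $\tilde\mu_N(J)$ is asymptotically Poisson with mean $|J|$. For a simple limiting process, convergence in distribution of the counts in all bounded Borel sets implies convergence of the point processes~\cite[Thm.~16.16]{Kal}. Hence $\tilde\mu_N$ converges to the Poisson process of intensity one.

\emph{Step 2: Restoring the top levels.} If $\alpha<1/2$, then $\|H_N-\tilde H_N\|=\OO(\alpha^m)=o(\Delta_N)$, and Weyl's inequality finishes the proof. In general, the eigenvalues of $\tilde H_N$ are $\tilde\lambda_N(x)=\lambda_m(x)+\sum_{m<j\le N}\sigma_jh_j$. Call $x$ exceptional if
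\[|\lambda_N(x)-\tilde\lambda_N(x)|>\sum_{j>m}\eta_j .\]
By~\eqref{eq:move} this has probability $\OO(\theta^m)$. Let $q_N(E)$ be the expected number of exceptional $x\in\Sigma_N$ for which $\lambda_N(x)$ or $\tilde\lambda_N(x)$ lies within $N\Delta_N$ of $E$. Then
\[\sum_N\int_\rr q_N(E)\,dE\le C\sum_NN\Delta_ND_N\,\theta^{\beta N}<\infty ,\]
so $q_N(E)\to0$ for almost every $E$. All other rescaled eigenvalues move by $o(1)$, and $\tilde\mu_N$ is tight. For these energies, $\mu_N(f)-\tilde\mu_N(f)\to0$ in probability for every continuous $f$ of compact support, which proves the theorem.
\end{proof}

\appendix

\section{A Logarithmic Bound on Level Attraction}\label{app:log}

This appendix contains the proof of Lemma~\ref{lem:log}. The discriminant of $A+t\NN$ has a degree which grows with the size of $A_1$. We replace it by a bounded analytic function with only $q=D(D-1)$ factors, where $D$ is the size of $A_0$.

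\begin{proof}[Proof of Lemma~\ref{lem:log}]
An eigenvector $\psi=\psi_0\oplus\psi_1$ as in the definition of $S_\delta$ has $\|\psi_1\|^2\le1/8$. Two orthonormal vectors of this kind exist only if $D\ge2$, which we now assume. The equation $\lambda\psi_0=A_0\psi_0+V\psi_1$ shows that the eigenvalue satisfies
\begin{equation}\label{eq:bounded}
|\lambda|\le\|A_0\|+w .
\end{equation}

\emph{Step 1: The analytic function.} For all but finitely many $z\in\mathbb C$, the matrix $A+z\NN$ has simple spectrum. The triples $(z,\lambda,\mu)$, with $\lambda\ne\mu$ two of its eigenvalues, form a finite covering of the punctured plane. It extends to a compact, possibly disconnected Riemann surface $\mathcal X$. On this surface $z$, $\lambda$ and $\mu$ are meromorphic, with poles only above $z=\infty$. Put
\[b=\frac z2-\lambda-\mu .\]
By Rellich's theorem~\cite[Thm.~II.6.1]{Kato}, the eigenvalues of $\NN+z^{-1}A$ are analytic in $z^{-1}$ near zero. Exactly $D$ of them vanish at $z=\infty$, and the others are at least one there. So $b$ has a simple pole at every point above $\infty$. At $q$ of these points $b/z\to1/2$, and at the others $b/z$ has a negative limit. In particular, $b$ is non-constant on every component of $\mathcal X$.

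Since $b$ is real whenever $z$ is real, the set
\[\mathcal X_+=\{\im b>0,\ \im z>0\}\]
is open and closed in $b^{-1}(\cp)$. Hence $b:\mathcal X_+\to\cp$ is a proper holomorphic map. Counting the solutions of $b=iy$ for large $y$ shows that its degree is $q$.

On $\mathcal X_+$ we have $\im(A+z\NN)\ge0$, and therefore $\im\lambda,\im\mu\ge0$. Thus both terms of
\[f=\frac1{\lambda+i}-\frac1{\mu+i}\]
lie in one disc of diameter one, and $|f|\le1$. It follows that
\[\Psi(\zeta)=\prod_{p\in\mathcal X_+,\ b(p)=\zeta}f(p),\]
with the points counted by multiplicity, is holomorphic on $\cp$ and bounded by one.

\emph{Step 2: A lower bound.} Let $r$ be the minimum of $1$ and the smallest gap of $A_0$, and let $y=1+4w^2/r$. Consider a point of $\mathcal X_+$ with $b=iy$. There $\im z=2(y+\im\lambda+\im\mu)$. The half-plane $\{\lambda':\im\lambda'\le\im z-y\}$ therefore contains $\lambda$, $\mu$ and the closed discs of radius $r/4$ around the eigenvalues of $A_0$.

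In this half-plane $\|(A_1+z\NN_1-\lambda')^{-1}\|\le1/y$. So the Schur complement
\[A_0-\lambda'-V(A_1+z\NN_1-\lambda')^{-1}V^*\]
is invertible unless $\lambda'$ is within $w^2/y<r/4$ of $\spec A_0$. This remains true when $V$ is scaled down to zero, so each disc contains exactly one eigenvalue of $A+z\NN$, counted with algebraic multiplicity. Hence $\lambda$ and $\mu$ lie in two different discs, and $|f|\ge\frac r2(\|A_0\|+2)^{-2}$. Jensen's inequality for bounded analytic functions now gives
\begin{equation}\label{eq:jensen}
\int_\rr\ln\frac1{|\Psi(u+i0)|}\,\frac{y\,du}{\pi(u^2+y^2)}\le\ln\frac1{|\Psi(iy)|}\le q\ln\frac{2(\|A_0\|+2)^2}r .
\end{equation}

\emph{Step 3: Boundary values.} Discard the finitely many $t$ at which $A+t\NN$ has a multiple eigenvalue. Let $\mathcal S\subset\mathcal X$ consist of the points $p=(t,\lambda,\mu)$ which witness $t\in S_\delta$. Near such a point $z$ is a local coordinate, and $d\lambda/dz=\langle\psi,\NN\psi\rangle\in[0,1/8]$ at $p$. The same holds for $\mu$, so $db/dz\in[1/4,1/2]$ at $p$.

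For small $\epsilon>0$, the value $b(p)+i\epsilon$ thus has a preimage in $\mathcal X_+$ which tends to $p$ as $\epsilon\downarrow0$. This has two consequences. First, $b$ is at most $q$-to-one on $\mathcal S$, so a change of variables gives $|b(\mathcal S)|\ge|S_\delta|/(4q)$. Second, $|f(p)|\le|\lambda-\mu|\le\delta$ implies $|\Psi(u+i0)|\le\delta$ for almost every $u\in b(\mathcal S)$. By~\eqref{eq:bounded}, all such $u$ satisfy $|u|\le1+2\|A_0\|+2w$. Inserting these facts into~\eqref{eq:jensen} proves the lemma.
\end{proof}

\section{Random Signed Sums}\label{app:rem}

We prove Proposition~\ref{prop:rem} by the method of factorial moments, following~\cite{BCMN,BK}. We use Gnedenko's local limit theorem~\cite[Ch.~VII]{Pet}: for independent copies of a variable with bounded density and finite variance, the densities of the centered and normalized sums converge uniformly to the Gaussian density.

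\begin{proof}[Proof of Proposition~\ref{prop:rem}]
The $p$-th factorial moment is $\sum_L\pp(Lh\in S^p)$, where $h=(h_1,\dots,h_k)$ and $L$ runs over the $p\times k$ sign matrices with distinct rows. It suffices to show that this sum tends to $\ell^p$. Matrices with two opposite rows do not contribute, since $S\cap(-S)=\emptyset$.

If $L$ has rank $r$, it has an $r\times r$ minor whose determinant is a non-zero integer. Integrating over the corresponding $r$ fields gives
\begin{equation}\label{eq:rank}
\pp(Lh\in S^p)\le(\|\varrho\|_\infty|S|)^r\le Ck^{r/2}2^{-kr}.
\end{equation}
Suppose $r<p$. Some row is a combination of $r$ independent rows, and at least two coefficients are non-zero because no two rows are equal or opposite. The square of such a linear form is not constant on $\{\pm1\}^r$. Hence the column space of $L$ contains at most $2^r-1$ sign vectors. The number of subspaces of $\rr^p$ spanned by sign vectors depends only on $p$, so there are at most $C(2^r-1)^k$ such matrices. By~\eqref{eq:rank} their contribution tends to zero.

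Call $L$ balanced if each $\xi\in\{\pm1\}^p$ occurs as a column $k_\xi$ times with $|k_\xi-2^{-p}k|\le k^{2/3}$. For large $k$, balanced matrices have rank $p$. By Hoeffding's inequality the others form a fraction $\OO(e^{-2k^{1/3}})$ of all $2^{kp}$ matrices, so~\eqref{eq:rank} also disposes of the unbalanced matrices of rank $p$.

Let $\bar h=\ee h_1$ and $\mathbf 1=(1,\dots,1)$. For balanced $L$,
\[k^{-1/2}(Lh-\bar h\,L\mathbf 1)=\sum_\xi\xi\,T_\xi ,\]
where the $T_\xi$ are independent and $\sqrt k\,T_\xi$ is a sum of $k_\xi$ centered fields. The density of each $T_\xi$ converges uniformly to a Gaussian of variance $2^{-p}(v-\bar h^2)$. The partial sum over $p$ linearly independent $\xi$ therefore has a uniformly convergent density, and convolution with the weakly convergent remainder preserves this property. Since $\sum_\xi\xi\xi^{\mathsf T}$ is $2^p$ times the identity, the density of $k^{-1/2}Lh$ at $y\in\rr^p$ equals
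\[\gamma_{v-\bar h^2}^{\otimes p}\big(y-k^{-1/2}\bar h\,L\mathbf 1\big)+o(1),\]
uniformly in $y$ and in balanced $L$. By the central limit theorem for $L\mathbf 1$, its average over balanced $L$ is $\gamma_v^{\otimes p}(y)+o(1)$, again uniformly in $y$. We integrate over $(k^{-1/2}S)^p$, a set of measure $\OO(2^{-kp})$, and multiply by the number $2^{kp}(1-o(1))$ of balanced matrices. The result is $\ell^p+o(1)$.
\end{proof}

\section{Delocalization Above the Threshold}\label{app:sharp}

Only the last term of~\eqref{eq:goe} is needed here. We bound the entries of an eigenvector through the eigenvectors of a minor, as in L.~Erd\H{o}s, B.~Schlein and H.-T.~Yau~\cite{ESY}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $N$ be large and write $D=D_N$ and $l=N^2$. Order the eigenvalues of $H_N$ as $e_1\le\dots\le e_D$. For $x\in\Sigma_N$, let $H^{(x)}$ be $H_N$ without row and column $x$, and let $w$ be the $x$-th column without its diagonal entry. The eigenvalue equation gives
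\[(H^{(x)}-e_i)\psi_i'=-\psi_i(x)\,w ,\]
where $\psi_i'$ is $\psi_i$ without its $x$-th entry.

For $i\le D-l$, let $P$ project onto the eigenvectors of $H^{(x)}$ with indices $i,\dots,i+l-1$. By interlacing, their eigenvalues lie in $[e_i,e_{i+l}]$, and so
\[|\psi_i(x)|\,\|Pw\|\le e_{i+l}-e_i .\]
Conditionally on $H_N-\alpha^N\Phi_N$ and $H^{(x)}$, the vector $w$ is Gaussian with covariance $\alpha^{2N}D^{-1}$ times the identity. Any Gaussian variable $Y$ of unit variance satisfies $\ee e^{-Y^2/2}\le2^{-1/2}$. Hence
\[\pp\Big(\|Pw\|^2<\frac{l\,\alpha^{2N}}{2D}\Big)\le e^{l/4}2^{-l/2}=e^{-cl}\]
with $c>0$. We take a union bound over $i$ and $x$ and use $\sum_i(e_{i+l}-e_i)\le2l\|H_N\|$ to get
\[\ee\frac1D\sum_i\|\psi_i\|_\infty\le D^2e^{-cl}+\frac lD+\frac{2\sqrt{2l}\;\ee\|H_N\|}{\alpha^N\sqrt D}\le CN^2\theta^{-N},\]
because $\ee\|H_N\|\le CN$. Finally, $\|\psi_i\|_4^4\le\|\psi_i\|_\infty$.
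\end{proof}

\end{document}
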